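\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fb}{\mathfrak{b}}
\begin{document}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\title{{\bf Extension of pluricanonical forms \\ with higher order poles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
\noindent We prove an extension theorem for pluriadjoint forms whose poles are worse than logarithmic. If $D$ is any smooth hypersurface in a projective $n$-fold $X$ and $H$ is ample, then every section of $m(K_X+2D+2nH)$ on $D$ extends to $X$. Nothing is assumed on the normal bundle or on base loci, and the coefficient $2$ of $D$ is optimal. For poles of arbitrary order, we show that the contribution of the poles to the plurigenera depends only on a fixed finite order neighbourhood of the polar divisor.
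\end{abstract}
\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective $n$-fold and let $D$ be a reduced divisor on $X$ with simple normal crossings. Lifting pluricanonical forms from $D$ to $X$ is the basic tool for studying canonical rings by induction on the dimension. It is usually available only for boundaries with coefficients at most $1$.

In this article we consider a boundary $D+G$, where $G$ is an effective divisor supported on $D$. We have two aims:
\begin{enumerate}
\item to extend pluriadjoint forms from the subscheme $G$, along which $(X,D+G)$ is not log canonical;
\item to deduce an invariance theorem for the plurigenera of such pairs.
\end{enumerate}
The forms will be twisted by a $\Q$-divisor of the following kind.

\begin{definition}\label{twist}
An ample $\Q$-divisor $M$ on $X$ is called a {\bf sufficient twist} for $(X,D)$, if $K_X+D+M$ is nef and $M\cdot C\geqq 2n$ for every rational curve $C\subset D$. $\square$
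\end{definition}

\noindent By the cone theorem, $2nH$ is a sufficient twist for every ample line bundle $H$. If $K_X+D$ is nef and $D$ contains no rational curve, then every ample $\Q$-divisor is a sufficient twist, however small it is.

\subsection{Logarithmic poles}
When $D$ is a fiber of a smooth projective family, the extension of pluricanonical forms is Siu's invariance of plurigenera (\cite{s1,s2}). Tsuji (\cite{tu}) derived it from the fact that his supercanonical metric restricts to an analytic Zariski decomposition (AZD) on every smooth fiber. For more general divisors see \cite{h-m,ta,e-p,d-h-p}. The case of K\"ahler families has recently been settled (\cite{lpwz}; see also \cite{h-l,l-r}).

In these results the pole along $D$ is logarithmic. A further pole can be absorbed in the twisting line bundle only when $\cO_X(D)$ has some semipositivity. In the other direction, the injectivity theorem of Esnault and Viehweg (\cite[Theorem 5.1]{e-v}, see also \cite{am}) shows that
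\[
H^0(X,K_X+D+G)\longrightarrow H^0(G,(K_X+D+G)|_G)
\]
is always surjective, but it concerns only the first power of the adjoint bundle. Hodge theory was applied to higher powers in \cite{le,c-p}, under conditions on the zero divisor of the section. The minimal model theory for pairs which are not log canonical (\cite{fu,ha}) requires nefness or semiampleness along the non log canonical locus. Our point is to allow arbitrary base loci there.

\subsection{Double poles}
\begin{theorem}\label{double}
Let $D$ be a smooth hypersurface in a smooth projective $n$-fold $X$, and let $H$ be an ample line bundle. Then
\[
H^0(X,m(K_X+2D+2nH))\longrightarrow H^0(D,m(K_X+2D+2nH)|_D)
\]
is surjective for every $m\geqq 1$.

More generally, let $M$ be an integral sufficient twist and put $N:=K_X+D+M$. Then every section of $(mN+jD)|_D$ extends to $X$ for $1\leqq j\leqq m$, and
\begin{equation}\label{formula}
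h^0(X,m(N+D))=\chi(X,mN)+\sum_{j=1}^{m}h^0(D,(mN+jD)|_D)
\end{equation}
holds. $\square$
\end{theorem}

\noindent In the Appendix we show that the first assertion fails for every rational coefficient of $D$ greater than $2$.

\begin{remark}\label{arbitrary}
Every line bundle $L_0$ on every smooth projective $(n-1)$-fold $D$ occurs as $(K_X+2D+2nH)|_D$. Indeed, take an ample $H_D$ such that $A:=K_D+2nH_D-L_0$ is ample. Embed $D$ in $X=\mathbb{P}(\cO_D\oplus A)$ with normal bundle $-A$, and let $H$ be the sum of the tautological bundle and the pullback of $H_D$. Hence the section rings in Theorem \ref{double} need not be finitely generated. $\square$
\end{remark}

\noindent The next corollary is the analogue for double poles of the restriction property in \cite{tu}.

\begin{corollary}\label{azd}
Put $L:=K_X+2D+2nH$ in Theorem \ref{double}. Suppose that $D$ is connected and $\kappa(D,L|_D)\geqq 0$. Then a semipositively curved metric with minimal singularities on $L$ restricts to an AZD of $L|_D$. $\square$
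\end{corollary}

\noindent For log canonically polarized pairs we obtain a statement without any twist.

\begin{corollary}\label{untwisted}
Suppose that $D$ is smooth and $K_X+D$ is ample. Then every section of $(mK_X+(m+j)D)|_D$ extends to $X$ for $1\leqq j\leqq m/(2n+1)$. If $D$ contains no rational curve, the same holds for $1\leqq j<m$. $\square$
\end{corollary}

\subsection{Poles of arbitrary order}
Let $G\neq 0$ be an effective integral divisor with $\Supp G\subset D$. We use local coordinates $(z_1,\dots,z_n)$ with $D=\{z_1\cdots z_r=0\}$, and denote by $g$ the monomial defining $G$. A germ of automorphism $\tau$ at a point of $\Supp G$ is said to be {\bf trivial modulo $G$}, if
\[
\tau^*z_i=z_i(1+gh_i)\quad(i\leqq r),\qquad \tau^*z_i=z_i+gh_i\quad(i>r)
\]
for some holomorphic functions $h_i$. This does not depend on the coordinates.

\begin{definition}\label{adm}
Let $\cL$ be a line bundle on $X$. A section $s\in H^0(G,\cL|_G)$ is said to have {\bf equisingular lifts}, if there exist open sets $U_\alpha\subset X$ covering $\Supp G$ and lifts $u_\alpha\in H^0(U_\alpha,\cL)$ of $s$ with the following property. For all $\alpha,\beta$ and at every point of $U_\alpha\cap U_\beta\cap\Supp G$, we have in a local frame
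\[
u_\beta=(1+gh)\cdot\tau^*u_\alpha,
\]
where $h$ is holomorphic and $\tau$ is trivial modulo $G$. $\square$
\end{definition}

\noindent The singularities of the lifts are arbitrary; they only have to be isomorphic to each other. If $G=D$ is smooth, every section has equisingular lifts (Lemma \ref{retract}). The following is our main theorem.

\begin{theorem}\label{main}
Let $M$ be a sufficient twist for $(X,D)$, let $m\geqq 1$ be a rational number, and let $\cL$ be a line bundle with
\[
\cL\sim_{\Q} m(K_X+D+G+M).
\]
Then $s\in H^0(G,\cL|_G)$ extends to $X$ if and only if it has equisingular lifts. In particular, if $s$ extends to a neighbourhood of $\Supp G$, then it extends to $X$. $\square$
\end{theorem}

\subsection{Variation of the plurigenera}
Let $(X',D',G')$ be a second triple as above. We say that the two triples {\bf agree along $G$}, if we are given an isomorphism $G\simeq G'$ with the following property: it extends locally to biholomorphisms $\phi_\alpha$ carrying $(D,G)$ to $(D',G')$, and all the germs $\phi_\alpha^{-1}\circ\phi_\beta$ are trivial modulo $G$. If $G=D$ is smooth, this just means that $D\simeq D'$ with isomorphic normal bundles.

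\begin{theorem}\label{family}
Suppose that $(X,D,G)$ and $(X',D',G')$ agree along $G$. Let $M,M'$ be integral sufficient twists, and suppose that $N:=K_X+D+M$ and $N':=K_{X'}+D'+M'$ have isomorphic restrictions to $G\simeq G'$. Then
\[
h^0(X,m(N+G))-\chi(X,mN)=h^0(X',m(N'+G'))-\chi(X',mN')
\]
holds for every $m\geqq 1$. $\square$
\end{theorem}

\noindent A section of $m(N+G)$ has a polar part supported on $mG$. Nevertheless the single thickening $G$ controls all $m$ at once. Since Euler characteristics are constant in flat families, we obtain the following.

\begin{corollary}\label{pg}
Let $(X_t,D_t,G_t,M_t)$ be a smooth projective family over a connected base. Suppose that any two members satisfy the hypotheses of Theorem \ref{family}. Then $h^0(X_t,m(K_{X_t}+D_t+G_t+M_t))$ is independent of $t$ for every $m\geqq 1$. $\square$
\end{corollary}

\begin{remark}
We have not been able to remove the twist in general. It is left open whether every section of $m(K_X+2D)|_D$ extends for every smooth $D$. That statement would contain Siu's theorem, whereas Theorem \ref{double} does not. The bound on rational curves is used only in Step 3 of Proposition \ref{nef}. $\square$
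\end{remark}

Three devices in the proof are borrowed. The dilution of an auxiliary ample divisor by iteration comes from \cite{s1}. Closing an ideal under derivations is familiar from resolution of singularities. The passage from relative to absolute nefness by lengths of extremal rays is standard in the minimal model program. What is added here is the choice of the derivations. It makes the local lifts agree on every divisor over $X$ along which they have a pole worse than logarithmic.

We work over $\mathbb{C}$ and use GAGA freely. Besides resolution of singularities and the Kawamata--Viehweg vanishing theorem, we need the following results.
\begin{description}
\item[Minimal models] (\cite[Theorem 1.2]{bchm}). Let $(Z,B)$ be a projective klt pair and let $Z\to X$ be birational. Then there is a projective klt pair $(Z',B')$, birational to $Z$ over $X$, such that $K_{Z'}+B'$ is nef over $X$. On a common resolution, the pullback of $K_Z+B$ equals that of $K_{Z'}+B'$ plus an effective divisor which is exceptional over $Z'$.
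\item[Cone theorem] (\cite[Theorem 3.7]{k-m}). For a projective klt pair $(Z,B)$ of dimension $n$, the cone $\overline{NE}(Z)$ is generated by its $(K_Z+B)$-nonnegative part and by rational curves $C$ with $0<-(K_Z+B)\cdot C\leqq 2n$.
\item[Negativity lemma] (\cite[Lemma 3.39]{k-m}). Let $h$ be a proper birational morphism of normal varieties. If $\Psi$ is an $h$-nef $\Q$-Cartier divisor with $h_*\Psi\leqq 0$, then $\Psi\leqq 0$.
\end{description}

\section{Proof of Theorem \ref{main}}
The restriction of a global section obviously has equisingular lifts. Conversely, let $s$ have equisingular lifts $\{u_\alpha\}$. We set
\[
N:=K_X+D+M,\qquad L:=N+G.
\]
For a prime divisor $E$ over $X$, let $a(E)\geqq 0$ denote its log discrepancy with respect to $(X,D)$. In local coordinates we put $\delta_i:=z_i\,\partial/\partial z_i$ for $i\leqq r$, and $\delta_i:=\partial/\partial z_i$ for $i>r$. These vector fields commute and generate $T_X(-\log D)$. Moreover $\delta_ig\in\mathbb{C}\cdot g$.

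\subsection{The ideal attached to $s$}
Fix an integer $\ell\geqq m$. On $U_\alpha$, let $\fb_\alpha$ be the smallest ideal sheaf which contains $u_\alpha$ and $g^\ell$ and is stable under $T_X(-\log D)\otimes\cO_X(-G)$. Here $u_\alpha$ is written in a local frame. For a multi-index $\gamma$ we have
\begin{equation}\label{leibniz}
g\delta_i\bigl(g^{|\gamma|}\delta^\gamma u_\alpha\bigr)
=g^{|\gamma|+1}\delta_i\delta^\gamma u_\alpha+c\,g\cdot g^{|\gamma|}\delta^\gamma u_\alpha
\end{equation}
for some constant $c$. Hence $\fb_\alpha$ is generated by $g^\ell$ and the finitely many functions $g^{|\gamma|}\delta^\gamma u_\alpha$ with $|\gamma|<\ell$. In particular it is coherent, and it is trivial outside $\Supp G$.

We also use the coherent ideal
\[
\fb_\alpha':=\fb_\alpha+\sum_{i=1}^n\cO_X\cdot\delta_i\fb_\alpha .
\]
It is independent of the coordinates and satisfies $g\fb'_\alpha\subset\fb_\alpha$.

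\begin{lemma}\label{glue}
The ideals $\fb_\alpha$ and $\fb'_\alpha$ glue to ideal sheaves $\fb$ and $\fb'$ on $X$, trivial outside $\Supp G$. Moreover
\[
u_\beta-u_\alpha\in g\fb'\qquad\mbox{and}\qquad \fb=(u_\alpha,g^\ell)+g\fb'
\]
hold. $\square$
\end{lemma}
{\bf Proof}. By (\ref{leibniz}) we have $g^{|\gamma|}\delta^\gamma u_\alpha\in g\fb'_\alpha$ for every $\gamma\neq 0$. This gives the second formula for $\fb_\alpha$.

Let $\tau$ be trivial modulo $G$. Taylor's formula reads
\[
\tau^*u_\alpha=\sum_\gamma\frac{h_1^{\gamma_1}\cdots h_n^{\gamma_n}}{\gamma!}\;
g^{|\gamma|}\,z_1^{\gamma_1}\cdots z_r^{\gamma_r}\,\partial^\gamma u_\alpha .
\]
For $\gamma\neq0$, the operator $z_1^{\gamma_1}\cdots z_r^{\gamma_r}\partial^\gamma$ is a polynomial of degree $|\gamma|$ in the $\delta_i$ without constant term. So the corresponding summand lies in $g\fb'_\alpha$. The sum over $|\gamma|>\ell$ is divisible by $g^{\ell+1}$, and hence also lies in $g\fb'_\alpha$.

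Therefore $u_\beta-u_\alpha\in g\fb'_\alpha\subset\fb_\alpha$. By minimality $\fb_\beta\subset\fb_\alpha$. Exchanging $\alpha$ and $\beta$, we get equality. $\square$

\subsection{Estimate of the ambiguity of the lifts}
\begin{lemma}\label{estimate}
For every prime divisor $E$ over $X$,
\[
\ord_E\fb'\geqq\ord_E\fb-a(E)
\]
holds. $\square$
\end{lemma}
{\bf Proof}. We work at a general point of $E$ on a smooth model. The form
\[
\Omega:=\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_r}{z_r}\wedge dz_{r+1}\wedge\cdots\wedge dz_n
\]
has order $a(E)-1$ along $E$. Let $\varphi\neq 0$ be a local holomorphic function on $X$. The form $(\delta_i\varphi/\varphi)\,\Omega$ is obtained from $\Omega$ by replacing the $i$-th factor by $d\varphi/\varphi$. It is a wedge product of logarithmic $1$-forms, so it has at most a simple pole along $E$. Thus $\ord_E(\delta_i\varphi)\geqq\ord_E\varphi-a(E)$. $\square$

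\subsection{Separation of zeros and poles}\label{model}
Let $\mu:Y\to X$ be a projective log resolution of $\fb$ and $D$ which is an isomorphism outside the zero set of $\fb$. Then $\Delta:=\mu^{-1}(D)_{red}$ has simple normal crossings and contains the exceptional locus. Define $\Q$-divisors $F$ and $P$ by
\[
\fb\cdot\cO_Y=\cO_Y(-mF),\qquad P:=\mu^*L-F .
\]
Since $\mu^*(K_X+D)=K_Y+\Delta-\sum_{E\subset\Delta}a(E)E$, we may write
\[
P=K_Y+\Delta+\Gamma-Q+\mu^*M.
\]
Here $\Gamma$ and $Q$ are the effective $\Q$-divisors without common components such that
\begin{equation}\label{gamma}
\Gamma-Q=\mu^*G-F-\sum_{E\subset\Delta}a(E)E .
\end{equation}

We may assume that
\[
\Supp\Gamma\cap\Supp Q=\emptyset .
\]
Indeed, for sufficiently divisible $k$, the ideal $\cO_Y(-k\Gamma)+\cO_Y(-kQ)$ is monomial with respect to $\Delta$. It becomes invertible on a smooth projective toroidal modification which is an isomorphism outside $\Supp\Gamma\cap\Supp Q$ (\cite{kkms}). Such a modification is crepant for $K_Y+\Delta$, so $\Gamma-Q$ is replaced by its pullback. The positive and negative parts of this pullback are disjoint. As $\Supp Q$ lies over the zero set of $\fb$, the new $\mu$ is still an isomorphism outside this zero set.

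\begin{lemma}\label{trivial}
$P$ is $\mu$-nef, and $P|_E\sim_\Q 0$ for every component $E$ of $\Gamma$. $\square$
\end{lemma}
{\bf Proof}. The line bundle $\mathcal{P}:=\mu^*\cL\otimes\cO_Y(-mF)\sim_\Q mP$ is generated over $X$. So $P$ is $\mu$-nef.

Let $E$ be a component of $\Gamma$. By (\ref{gamma}),
\[
\ord_EG>a(E)+\frac1m\ord_E\fb .
\]
Hence $\ord_E(g^\ell)>\ord_E\fb$. By Lemma \ref{estimate} we also have $\ord_E(g\fb')>\ord_E\fb$. In other words, $g^\ell$ and the elements of $g\fb'$ vanish on $E$ when they are viewed as local sections of $\mathcal{P}$.

By Lemma \ref{glue}, the sections $\mu^*u_\alpha$ therefore generate $\mathcal{P}$ along $E$ and coincide on $E$. They define a nowhere vanishing section of $\mathcal{P}|_E$. $\square$\vspace{3mm}

Every $\mu$-exceptional divisor lies in $\Supp F$. So we can fix a $\mu$-exceptional $\Q$-divisor $E_0$ such that
\[
0\leqq E_0\leqq F\qquad\mbox{and}\qquad A:=\mu^*M-E_0\ \mbox{ is ample}.
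\]

\subsection{Construction of a nef divisor}
We set
\[
T:=K_Y+\Delta+\Gamma+\mu^*M,\qquad Q':=\Gamma+\sum_{E\subset\Delta}a(E)E .
\]
Then $Q'$ is effective and supported on $\Delta$, and
\begin{equation}\label{two}
T=P+Q=\mu^*N+Q'
\end{equation}
holds.

Let us call a positive rational number $\lambda$ {\bf attainable}, if there exist a birational morphism $\nu:Z\to Y$ from a smooth projective variety and a $\Q$-divisor $S$ on $Z$ such that
\[
0\leqq S\leqq\nu^*Q,\qquad S\leqq\nu^*Q',\qquad R:=\nu^*(T+\lambda A)-S\ \mbox{ is nef}.
\]
These conditions are preserved by pullback to a higher model.

\begin{proposition}\label{nef}
Every positive rational number is attainable. $\square$
\end{proposition}
{\bf Proof}. Every large $\lambda$ is attainable with $S=0$. A number greater than an attainable one is again attainable.

Fix a rational $\varepsilon>0$. By Lemma \ref{trivial}, there is a positive integer $p$ such that $\Gamma+p(P+\varepsilon A)$ is nef on every component of $\Gamma$. We shall prove that if $\lambda\geqq\varepsilon$ is attainable, then so is
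\[
\lambda_1:=\frac{p\lambda+\varepsilon/2}{p+1}.
\]
Since $p$ does not depend on $\lambda$, finitely many repetitions give an attainable number less than $\varepsilon$. This will prove the proposition.

Let $\nu,S,R$ be data for $\lambda$, and put $f:=\mu\circ\nu$. We may assume that $\nu$ is a log resolution of $(Y,\Delta)$.\vspace{2mm}

\noindent{\em Step 1. Absorbing $\Gamma$ in a klt boundary.}
We claim that $\nu^*\Gamma+pR$ is nef. Its degree is clearly nonnegative on a curve $C$ with $\nu(C)\not\subset\Supp\Gamma$. If $\nu(C)\subset\Supp\Gamma$, then $C$ is disjoint from $\nu^*Q$ and from $S$. In this case
\[
(\nu^*\Gamma+pR)\cdot C=(\Gamma+p(P+\lambda A))\cdot\nu_*C\geqq0 ,
\]
which proves the claim.

Now we set
\[
W:=\nu^*\Bigl(T+\frac\varepsilon2A\Bigr)+pR=(p+1)\,\nu^*(T+\lambda_1A)-pS .
\]
Take a rational $0<\eta<1$ such that $\eta\Delta+\frac\varepsilon2A$ is ample. Then
\[
W-f^*M=\nu^*(K_Y+(1-\eta)\Delta)+V,
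\]
where
\[
V:=\nu^*\Bigl(\eta\Delta+\frac\varepsilon2A\Bigr)+\nu^*\Gamma+pR
\]
is nef and big.

Write $\nu^*(K_Y+(1-\eta)\Delta)+J=K_Z+B_0$, where $(Z,B_0)$ is klt and $J\geqq0$ is $\nu$-exceptional. A nef and big $\Q$-divisor is $\Q$-linearly equivalent to an ample $\Q$-divisor plus an arbitrarily small multiple of a fixed effective divisor. Hence there is a klt pair $(Z,B)$ with
\[
W+J\sim_\Q K_Z+B+f^*M .
\]

\noindent{\em Step 2. The minimal model over $X$.}
Let $f':(Z',B')\to X$ be a minimal model of $(Z,B)$ over $X$. Let $\rho:Z_1\to Z$ and $q:Z_1\to Z'$ be a common resolution. Then
\[
\rho^*(K_Z+B)=q^*(K_{Z'}+B')+\Phi
\]
with $\Phi\geqq 0$ and $q_*\Phi=0$. Put $\nu_1:=\nu\circ\rho$ and
\[
S_1:=\frac{p\,\rho^*S+\Phi-\rho^*J}{p+1},\qquad R_1:=\nu_1^*(T+\lambda_1A)-S_1 .
\]
We have
\begin{equation}\label{R1}
(p+1)R_1=\rho^*(W+J)-\Phi\sim_\Q q^*(K_{Z'}+B'+f'^*M).
\end{equation}
In particular $R_1$ is nef over $X$, so $-S_1$ is $\nu_1$-nef. Since $\nu_{1*}S_1\geqq0$, the negativity lemma gives $S_1\geqq 0$.

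By (\ref{two}) and Lemma \ref{trivial}, the divisor
\[
W-\nu^*Q=\nu^*\Bigl(P+\frac\varepsilon2A\Bigr)+pR
\]
is nef over $X$. By (\ref{R1}), it follows that
\[
\Psi:=\rho^*(W-\nu^*Q)-(p+1)R_1=\Phi-\rho^*J-\nu_1^*Q
\]
is $q$-nef. As $q_*\Psi\leqq0$, the negativity lemma gives $\Phi-\rho^*J\leqq\nu_1^*Q$. Together with $S\leqq\nu^*Q$, this yields $S_1\leqq\nu_1^*Q$.

The same argument, with $\mu^*N$ and $Q'$ in place of $P$ and $Q$, yields $S_1\leqq\nu_1^*Q'$.\vspace{2mm}

\noindent{\em Step 3. Nefness of $R_1$.}
Suppose that $R_1$ is not nef. By (\ref{R1}), $K_{Z'}+B'+f'^*M$ is not nef. Since $f'^*M$ is nef, the cone theorem provides a rational curve $C\subset Z'$ such that
\[
0\leqq f'^*M\cdot C<-(K_{Z'}+B')\cdot C\leqq 2n .
\]
This curve is not contracted by $f'$, because $K_{Z'}+B'$ is nef over $X$. So $f'(C)$ is a rational curve with $M\cdot f'(C)<2n$. By Definition \ref{twist}, it is not contained in $D$.

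Let $C_1\subset Z_1$ be a curve mapping onto $C$. Then $R_1\cdot C_1<0$ by (\ref{R1}). On the other hand, (\ref{two}) gives
\[
R_1=\nu_1^*(\mu^*N+\lambda_1A)+(\nu_1^*Q'-S_1).
\]
The first summand is nef. By Step 2 the second is effective and lies over $D$, so it does not contain $C_1$. Hence $R_1\cdot C_1\geqq0$, a contradiction.

Thus $\nu_1,S_1,R_1$ show that $\lambda_1$ is attainable. $\square$

\subsection{Completion of the proof of Theorem \ref{main}}
We apply Proposition \ref{nef} with $\lambda=1/m$, and again put $f=\mu\circ\nu$. Then
\[
R=f^*\Bigl(L+\frac1mM\Bigr)-F',\qquad
F':=\nu^*\Bigl(F+\frac1mE_0-Q\Bigr)+S .
\]
Since $S\leqq\nu^*Q$ and $E_0\leqq F$, we have
\begin{equation}\label{upper}
(m-1)F'\leqq\Bigl(m-\frac1m\Bigr)\nu^*F .
\end{equation}
The components of $D$ have log discrepancy $0$. So (\ref{gamma}) shows that $\mu_*Q\leqq\mu_*F$, and hence $f_*F'\geqq 0$.

Take a rational $0<\eta<1$ such that $\frac1mM+\eta D$ is ample, and set
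\[
\Xi:=(1-\eta)f^*D+(m-1)F' .
\]
Passing to a higher model, we may assume that $\Xi$ has simple normal crossing support. Because $f_*\Xi\geqq0$, the sheaf
\[
\mathcal{J}:=f_*\cO_Z(K_{Z/X}-\lfloor\Xi\rfloor)
\]
is an ideal sheaf on $X$.

From $\cL-G-K_X\sim_\Q D+M+(m-1)L$ we obtain
\[
f^*(\cL-G-K_X)-\Xi\sim_\Q(m-1)R+f^*\Bigl(\frac1mM+\eta D\Bigr).
\]
The right hand side is nef and big. By the Kawamata--Viehweg vanishing theorem and the Leray spectral sequence,
\begin{equation}\label{vanish}
H^1(X,\cL(-G)\otimes\mathcal{J})=0
\end{equation}
holds.

\begin{lemma}\label{inclusion}
$\fb'\subset\mathcal{J}$ holds. $\square$
\end{lemma}
{\bf Proof}. Let $E$ be a prime divisor on $Z$. We have $\ord_EK_{Z/X}+1=a(E)+\ord_ED$. So it suffices to prove that
\[
\ord_E\fb'+a(E)+\eta\ord_ED>(m-1)\ord_EF' .
\]
If $\ord_E\fb=0$, the right hand side is nonpositive by (\ref{upper}). The left hand side is positive, since $(X,(1-\eta)D)$ is klt.

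If $\ord_E\fb>0$, the left hand side is at least $\ord_E\fb=m\ord_E\nu^*F$ by Lemma \ref{estimate}. By (\ref{upper}), this is strictly greater than the right hand side. $\square$\vspace{3mm}

Consider the sections $u_\alpha$ on $U_\alpha$, together with the zero section on $X\setminus\Supp G$. By Lemmas \ref{glue} and \ref{inclusion}, they define a global section of $\cL/(\cL(-G)\otimes\mathcal{J})$. By (\ref{vanish}), this section comes from some $u\in H^0(X,\cL)$. Since $\mathcal{J}\subset\cO_X$, we have $u|_G=s$. Theorem \ref{main} is proved. $\square$

\section{Dependence of the plurigenera on the embedding}
Let $M$ be an integral sufficient twist and put $N=K_X+D+M$. For $1\leqq j\leqq m$ we have
\[
mN+jG=j\Bigl(K_X+D+G+M+\frac{m-j}{j}N\Bigr).
\]
Since $N$ is nef, $M+\frac{m-j}{j}N$ is again a sufficient twist. So Theorem \ref{main} applies to $mN+jG$.

Let $I_{m,j}$ be the image of $H^0(X,mN+jG)$ in $H^0(G,(mN+jG)|_G)$. The divisor $mN-K_X-D$ is ample, so the higher cohomology of $mN$ vanishes by the Kawamata--Viehweg theorem. Filtering by the order of the pole along $G$, we get
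\begin{equation}\label{sum}
h^0(X,m(N+G))=\chi(X,mN)+\sum_{j=1}^m\dim I_{m,j}.
\end{equation}

\subsection{Proof of Theorem \ref{double}}
\begin{lemma}\label{retract}
Suppose that $G=D$ is smooth. Then, for every line bundle $\cL$ on $X$, every $s\in H^0(D,\cL|_D)$ has equisingular lifts. $\square$
\end{lemma}
{\bf Proof}. Cover $D$ by charts $U_\alpha$, each carrying a holomorphic retraction $r_\alpha:U_\alpha\to U_\alpha\cap D$ and a frame $e_\alpha$ of $\cL$. Write $s=s_\alpha e_\alpha|_D$ and put $u_\alpha:=(s_\alpha\circ r_\alpha)\,e_\alpha$.

Near a point of $U_\alpha\cap U_\beta\cap D$, take coordinates $(x,y)$ with $D=\{x=0\}$ and $r_\alpha(x,y)=y$. Then $\tau(x,y):=(x,r_\beta(x,y))$ is trivial modulo $D$, and $r_\alpha\circ\tau=r_\beta$.

Write $e_\beta=\theta e_\alpha$. In the frame $e_\alpha$ we have
\[
u_\beta=\frac{\theta}{\theta\circ r_\beta}\cdot\tau^*u_\alpha .
\]
The first factor equals $1$ on $D$, as required. $\square$\vspace{3mm}

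By Theorem \ref{main} and Lemma \ref{retract}, we have $I_{m,j}=H^0(D,(mN+jD)|_D)$. Then (\ref{sum}) becomes (\ref{formula}). The first assertion of Theorem \ref{double} is the case $M=2nH$, $j=m$. $\square$\vspace{3mm}

\noindent{\bf Proof of Corollary \ref{azd}}. Every section of $mL|_D$ extends to $X$. The extension is bounded with respect to the $m$-th power of a metric with minimal singularities. Hence this metric is not identically $+\infty$ on $D$, and every section of $mL|_D$ is square integrable for its $m$-th power. This is the defining property of an AZD. $\square$\vspace{3mm}

\noindent{\bf Proof of Corollary \ref{untwisted}}. In both cases $M:=\frac{m-j}{j}(K_X+D)$ is a sufficient twist, and
\[
mK_X+(m+j)D=j(K_X+2D+M).
\]
Apply Theorem \ref{main} and Lemma \ref{retract}. $\square$

\subsection{Proof of Theorem \ref{family}}
If $\tau$ is trivial modulo $G$, then $\tau^*g/g\in 1+(g)$. So the maps $\phi_\alpha$ induce an isomorphism $\cO_G(G)\simeq\cO_{G'}(G')$. Hence $\cL:=mN+jG$ and $\cL':=mN'+jG'$ have isomorphic restrictions to $G$. After refining the cover, we lift this isomorphism to isomorphisms $\iota_\alpha:\phi_\alpha^*\cL'\to\cL$.

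Let $u'\in H^0(X',\cL')$, and put $u_\alpha:=\iota_\alpha(\phi_\alpha^*u')$. In local frames,
\[
u_\alpha=\theta_\alpha\cdot(u'\circ\phi_\alpha),
\]
where the $\theta_\alpha$ are units which agree modulo $g$. With $\tau:=\phi_\alpha^{-1}\circ\phi_\beta$ we get
\[
u_\beta=\frac{\theta_\beta}{\tau^*\theta_\alpha}\cdot\tau^*u_\alpha,
\qquad \frac{\theta_\beta}{\tau^*\theta_\alpha}\in1+(g).
\]
Thus $u'|_{G'}$, regarded as a section of $\cL|_G$, has equisingular lifts. By Theorem \ref{main} it extends to $X$.

This shows that $I_{m,j}$ contains the corresponding space for $X'$. By symmetry the two spaces are equal, and the theorem follows from (\ref{sum}). $\square$

\section{Appendix}
The following example shows that the coefficient of $D$ in Theorem \ref{double} cannot be increased.

\begin{theorem}\label{sharp}
For every rational $c>2$ there exist a smooth projective threefold $X$, a smooth surface $D\subset X$ and an ample line bundle $H$ such that
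\[
H^0(X,m(K_X+cD+6H))\longrightarrow H^0(D,m(K_X+cD+6H)|_D)
\]
is not surjective for any sufficiently divisible $m>0$. $\square$
\end{theorem}
{\bf Proof}. For a positive integer $e$, consider the twisted Euler sequence
\[
0\to\cO(-e-1)\to\cO(-e)^{\oplus2}\to\cO(1-e)\to0
\]
on $\mathbb{P}^1$. Let $X$ be the bundle of lines in $\cO\oplus\cO(-e)^{\oplus2}$. Let $D$ be the subbundle of lines in $\cO\oplus\cO(-e-1)$, and let $C\subset D$ be the section given by the summand $\cO$.

Denote by $\xi$ the class of $\cO_X(1)$, so that $\xi\cdot C=0$, and by $\Pi$ the class of a fiber. Then
\[
K_X=-3\xi+(2e-2)\Pi,\qquad D=\xi+(1-e)\Pi ,
\]
and $H:=\xi+\Pi$ is ample. Hence
\[
K_X+cD+6H=(c+3)\xi-\beta\,\Pi,\qquad\beta:=(c-2)(e-1)-6 .
\]
Choose $e$ so large that $\beta>0$. Graded by the order $k$ of vanishing along $C$, the source and the target of the restriction map are respectively
\[
\bigoplus_{k=0}^{m(c+3)}H^0(\mathbb{P}^1,\cO(ke-m\beta))^{\oplus(k+1)}
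\quad\mbox{and}\quad
\bigoplus_{k=0}^{m(c+3)}H^0(\mathbb{P}^1,\cO(k(e+1)-m\beta)).
\]
Every section on $X$ therefore vanishes along $C$ to order at least $m\beta/e$. On $D$ there is a section of the smaller order $m\beta/(e+1)$, and it cannot be extended. $\square$

{\small
\begin{thebibliography}{99}
\bibitem{am} F. Ambro, An injectivity theorem, Compos. Math. 150 (2014).
\bibitem{bchm} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem{c-p} J. Cao and M. P\u{a}un, Infinitesimal extension of pluricanonical forms, arXiv:2012.05063.
\bibitem{d-h-p} J.-P. Demailly, C. Hacon and M. P\u{a}un, Extension theorems, non-vanishing and the existence of good minimal models, Acta Math. 210 (2013).
\bibitem{e-p} L. Ein and M. Popa, Extension of sections via adjoint ideals, arXiv:0811.4290.
\bibitem{e-v} H. Esnault and E. Viehweg, Lectures on vanishing theorems, DMV Seminar 20, Birkh\"auser (1992).
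\bibitem{fu} O. Fujino, Fundamental theorems for the log minimal model program, Publ. Res. Inst. Math. Sci. 47 (2011).
\bibitem{h-m} C. Hacon and J. McKernan, Boundedness of pluricanonical maps of varieties of general type, Invent. Math. 166 (2006).
\bibitem{ha} K. Hashizume, Minimal model program for normal pairs along log canonical locus, preprint (2023).
\bibitem{h-l} Z. Hu and K. Liu, Invariance of log plurigenera in families of compact K\"ahler manifolds, arXiv:2611.34933.
\bibitem{kkms} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, Toroidal embeddings I, Lecture Notes in Math. 339, Springer (1973).
\bibitem{k-m} J. Koll\'ar and S. Mori, Birational geometry of algebraic varieties, Cambridge University Press (1998).
\bibitem{le} M. Levine, Pluri-canonical divisors on K\"ahler manifolds, Invent. Math. 74 (1983).
\bibitem{l-r} Yi Li and S. Rao, Invariance of plurigenera under the good Zariski decomposition assumption, arXiv:2611.36175.
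\bibitem{lpwz} Yinji Li, M. P\u{a}un, Z. Wang and X. Zhou, Psh variation of singular K\"ahler--Einstein metrics and invariance of plurigenera for smooth K\"ahler families, arXiv:2610.07826.
\bibitem{s1} Y.-T. Siu, Invariance of plurigenera, Invent. Math. 134 (1998).
\bibitem{s2} Y.-T. Siu, Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type, in Complex Geometry, Springer (2002).
\bibitem{ta} S. Takayama, Pluricanonical systems on algebraic varieties of general type, Invent. Math. 165 (2006).
\bibitem{tu} H. Tsuji, Canonical singular hermitian metrics on relative canonical bundles, arXiv:0704.0566.
\end{thebibliography}
}
\end{document}
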